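\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\DontPrintSemicolon
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\OPTI}{\mathrm{OPT}_{\mathrm{int}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\El}{\mathsf{E}}
\newcommand{\St}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{Tight Bounds for Local Computation of Set Cover}
\author{Claude}
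\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Local Computation Algorithms (LCAs) for set systems with sets of size at most $s$ and elements of frequency at most $t$. We give an LCA that makes $s^{O(1)}t^{O(\log s/\log\log s)}$ queries and produces a cover of expected size $O(\log s)$ times the fractional optimum. The best previous bound was $t^{O(\log s)}$, due to [Mitrovi\'c et al., 2026], who improved on [Grunau et al., SODA'20].

We also prove that $t^{\Omega(\log s/\log\log s)}$ queries are necessary once $t$ exceeds a fixed power of $\log s$. Hence the new exponent is optimal up to a constant factor, and no LCA achieves an $O(\log s)$-approximation with $\poly(s,t)$ queries. Both bounds extend to every approximation ratio $\alpha\ge\log s$, with $\log\alpha$ in place of $\log\log s$.

The algorithm lets the weight of a set decay polynomially with time, so that a useful set rarely has to be found again from scratch. The lower bound hides a hierarchy of useful sets, each level of which can only be recognized by searching the level below it.
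\end{abstract}

\section{Introduction}

An instance of set cover consists of a universe $\cE$ of $n$ elements and a family $\cS$ of subsets of $\cE$. The task is to cover $\cE$ with few members of $\cS$. Throughout, no set has more than $s$ elements and no element lies in more than $t$ sets. The greedy algorithm finds a cover within a factor $O(\log s)$ of the fractional optimum $\OPT$~\cite{Joh,Lov}. A \emph{local computation algorithm} (LCA)~\cite{RTVX,ARVX} has to decide whether one given set belongs to such a cover while reading only a small part of the instance. Its answers for different sets must be consistent.

\paragraph{LCAs from greedy and distributed algorithms.}
Local simulations of the greedy algorithm~\cite{NO,YYI} lead to a query complexity of $(st)^{O(s)}$. The distributed algorithm of Kuhn, Moscibroda and Wattenhofer~\cite{KMW} takes $O(\log s\log t)$ rounds, and the reduction of Parnas and Ron~\cite{PR} turns it into an LCA with $(st)^{O(\log s\log t)}$ queries.

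\paragraph{LCAs from sparsification.}
Grunau, Mitrovi\'c, Rubinfeld and Vakilian~\cite{GMRV} obtained an expected $O(\log s)$-approximation with
\[
s^{O(\log s)}\,t^{O(\log s\,(\log\log s+\log\log t))}
\]
queries. Recently Mitrovi\'c, Ramachandran, Rubinfeld and Singhal~\cite{MRRS} reduced this to $t^{O(\log s)}=2^{O(\log s\log t)}$, which amounts to a constant factor for each round of the distributed algorithm. They left two questions open.
\begin{quote}
\emph{Can an $O(\log s)$-approximate set cover be computed locally with $2^{o(\log s\log t)}$ queries? Can it be computed with $\poly(s,t)$ queries?}
\end{quote}
We answer the first question positively, as $s$ and $t$ grow, and the second negatively.

\begin{theorem}\label{thm:upper}
For $\log s\le\alpha\le s$ there is an LCA with query complexity $s^{O(1)}t^{O(\log s/\log\alpha)}$ that always produces a set cover, of expected size $O(\alpha)\cdot\OPT$. In particular,
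\[
s^{O(1)}\,t^{O(\log s/\log\log s)}
\]
queries suffice for expected size $O(\log s)\cdot\OPT$. The same number of queries suffices for a fractional cover of expected value $O(\OPT)$.
\end{theorem}

For $t=\poly\log s$ this is $\poly(s)$, compared with $s^{O(\log\log s)}$ in~\cite{MRRS}. Our lower bound holds even for fractional answers, and even against the size $\OPTI$ of a smallest integral cover.

\begin{theorem}\label{thm:lower}
Let $\alpha\ge\log s$, $s\ge\alpha^{126}$ and $t\ge\alpha^{18}$. Suppose that an LCA answers each set $S$ with a number $x_S\in[0,1]$. Suppose that on every instance the answers form a fractional cover with probability at least $1/2$, and $\E\sum_S x_S\le\alpha\cdot\OPTI$. Then its query complexity exceeds
\[
t^{\log s/(36\log\alpha)}.
\]
This holds already for instances with $\log n=O((t+\log s)\log t)$.
\end{theorem}

Taking $t=s$ shows that not even $\poly(s,t,\log n)$ queries suffice for a ratio of $\poly\log s$. Together, the theorems determine the exponent wherever the complexity is not polynomial.

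\begin{corollary}\label{cor:tight}
There is a constant $C$ such that the following holds for $C\log s\le\alpha\le s$. The optimal query complexity of an LCA for set cover with expected size at most $\alpha\cdot\OPTI$ is $t^{\Theta(\log s/\log\alpha)}$ if $s\ge\alpha^{126}$ and $t\ge\alpha^{18}$. Otherwise it is at most $(st)^{O(1)}$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:upper} with $\alpha/C$, and note that $\log(\alpha/C)=\Omega(\log\alpha)$. If $t\ge\alpha^{18}$, the factor $s^{O(1)}$ is absorbed by $t^{O(\log s/\log\alpha)}$. If $t<\alpha^{18}$ or $s<\alpha^{126}$, the bound is $(st)^{O(1)}$. The lower bound is Theorem~\ref{thm:lower}.
\end{proof}

Theorem~\ref{thm:upper} is proved in Sections~\ref{sec:base} and~\ref{sec:sim}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. We have not optimized any constants, including the one in the approximation ratio.

\subsection{The Local Computation Model}

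We view an instance as its bipartite incidence graph, whose \emph{vertices} are the sets and the elements. Different sets may have the same members, and every element lies in some set. A \emph{query} names any vertex and returns its list of neighbors. This is the convention of~\cite{GMRV}. Charging for each neighbor separately costs a factor $O(s+t)$, which does not affect Theorem~\ref{thm:upper}.

\begin{definition}
An LCA for set cover knows $s$, $t$, $n$ and $|\cS|$, and can read a random tape. Given a set $S$, it makes queries and announces whether $S$ is chosen. The answer depends only on $S$, the instance and the tape, and the chosen sets must cover $\cE$. Its query complexity is the largest number of queries made for one answer.
\end{definition}

The tape supplies independent uniform numbers in $[0,1]$, and expectations are over the tape. We do not address the seed length.

\subsection{Roadmap and Our Technical Contributions}

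\paragraph{Weights with a long memory (Section~\ref{sec:base}).}
The algorithms of~\cite{GMRV,MRRS} run $\log s$ stages. Between stages, the price that an element is willing to pay doubles. Within each stage, the sampling probability of a set climbs from $1/t$ to $1$ in $\log t$ rounds. We allow only $O(1+\log t/\log\alpha)$ rounds for each doubling of the prices. A full climb then spans many doublings, and meanwhile the total price of the elements of a set can overshoot by a power of $\alpha$. This is affordable only if each set makes few long climbs.

To arrange this, a set that was useful with weight $w$ retains weight of order $w/k^2$ after $k$ further rounds. Because $\sum_k k^{-2}$ converges, this memory costs only a constant factor. Because it fades slowly, a set cannot lose much weight without being idle for a long time. Lemma~\ref{lem:load} makes this precise and is the main new step of the upper bound.

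The update rule is modeled on the mixing of past posteriors of Bousquet and Warmuth~\cite{BW} in online learning. Updating primal and dual weights by sampling from each other is a familiar idea~\cite{GK,KY}; see also~\cite{GKL}.

\paragraph{A constant factor per round (Section~\ref{sec:sim}).}
In each round a vertex samples its neighbors according to their weights. It filters the sample using older weights, which are cheaper to compute, and stops early if too many candidates remain. This method and the resulting recurrence come from Kapralov et al.~\cite{KMNT} and Ghaffari~\cite{Gha}, and were brought to set cover in~\cite{MRRS}. We use a version that treats sets and elements alike, and we analyze it from scratch.

\paragraph{A hidden hierarchy (Section~\ref{sec:lower}).}
The hard instances have $\Theta(\log s/\log\alpha)$ types of elements. An element of type $j$ has a few useful sets among many decoys, and recognizing them requires recognizing type $j-1$. Each level therefore multiplies the number of queries by $t^{\Omega(1)}$. Hiding a useful neighbor among decoys goes back to~\cite{PR}. The plan of stacking hidden labels and reducing to a guessing problem on trees follows the matching lower bound of Behnezhad, Roghani and Rubinstein~\cite{BRR}. Our instances and analysis are different. We bound total variation distance by a multiple of the \emph{expected} number of queries, and show that such bounds compose along a tree.

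\section{Preliminaries}

\paragraph{Notation.}
Logarithms are to base $2$. Since $s$ and $t$ are upper bounds, we assume $s\ge4$ and $t\ge2$. The neighbors of a vertex $v$ form the set $N(v)$. The \emph{first set} of an element is the first entry of its list. We write $x^+=\max\{x,0\}$, and $\one[\cdot]$ for an indicator.

\paragraph{Fractional covers.}
A fractional cover is a vector $x\ge0$ with $\sum_{S\ni e}x_S\ge1$ for all $e$, and its value is $\sum_Sx_S$. If $x^*$ is an optimal one, then every $y\in\mathbb{R}_{\ge0}^{\cE}$ satisfies
\begin{equation}\label{eq:dual}
\sum_e y_e\le\sum_S x^*_S\sum_{e\in S}y_e .
\end{equation}
In particular, $n/s\le\OPT\le\OPTI$.

\section{The Base Algorithm}\label{sec:base}

Fix $\alpha\in[\log s,s]$ and let
\[
V=64+\Big\lceil\frac{17\log t}{\log\alpha}\Big\rceil,\qquad
T=12V\lceil\log s\rceil,\qquad
\gamma=1+\frac1V,\qquad
\omega=\frac1{100\,tV}.
\]
Algorithm~\ref{alg:base} runs for $T$ rounds. In round $r$ an element $e$ has a weight $y_e(r)$, its price, and a set $S$ has a weight $w_S(r)$. We write $z_v(r)$ for the weight of a vertex of either sort. The \emph{load} of $v$ is
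\[
\ell_v(r)=\sum_{u\in N(v)}z_u(r).
\]
In every round each vertex runs Algorithm~\ref{alg:test}, and we say that it is \emph{hit} if the result is $1$. A hit lowers the weight of an element and raises the weight of a set. The test uses independent uniform numbers $\rho_{v,u,r}\in[0,1]$, one for each ordered pair of adjacent vertices and each round.

\begin{algorithm}[ht]
\caption{The base algorithm.}\label{alg:base}
$y_e(0)\gets1/s$ for every element $e$, and $w_S(0)\gets\omega$ for every set $S$\;
\For{round $r=0$ \KwTo $T-1$}{
  $H_v(r)\gets\textsc{Test}(v,r)$ for every vertex $v$\;
  $y_e(r+1)\gets\gamma\cdot16^{-H_e(r)}\cdot y_e(r)$ for every element $e$\;
  $w_S(r+1)\gets\min\Big\{1,\ \omega+\sum_{i=0}^{r}\frac{2H_S(i)\,w_S(i)}{(r+1-i)^2}\Big\}$ for every set $S$\;
}
$X_S\gets\sum_{r=0}^{T-1}(w_S(r)-\omega)$ for every set $S$\;
select each set $S$ independently with probability $1-\exp(-15X_S)$\;
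\Return{the selected sets, and the first set of each element that they do not cover}
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\textsc{Test}(v,r)$}\label{alg:test}
\For{$i=0$ \KwTo $r$}{
  $C_i\gets\{u\in N(v):\rho_{v,u,r}\le3^{r-i}z_u(i)\}$\;
  \lIf{$|C_i|\ge18^{r-i}$}{\Return{$1$}}
}
\Return{$0$}
\end{algorithm}

\subsection{Correctness and Basic Properties}

The last line of Algorithm~\ref{alg:base} guarantees that the output is a cover. We need two further properties. Let $\cF_r$ denote the randomness of the rounds before $r$. It determines all weights $z_v(i)$ with $i\le r$. Put $p_v(r)=\Pr[H_v(r)=1\mid\cF_r]$.

\begin{lemma}\label{lem:growth}
For all $v$ and $r$ we have $z_v(r+1)\le3z_v(r)$.
\end{lemma}
\begin{proof}
For elements this holds because $\gamma\le2$. For a set with $w_S(r)=1$ it is immediate. Otherwise $w_S(r)$ equals the second argument of the minimum that defines it. In passing to $w_S(r+1)$, the existing terms of that sum do not increase, and the new term is at most $2w_S(r)$.
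\end{proof}

\begin{lemma}\label{lem:test}
For all $v$ and $r$,
\[
1-\exp(-\ell_v(r))\le p_v(r)\le\sum_{i=0}^r6^{-(r-i)}\ell_v(i).
\]
Moreover, $v$ is hit in round $r$ whenever some neighbor $u$ has $z_u(r)\ge1$.
\end{lemma}
\begin{proof}
The vertex is hit if $C_r\neq\emptyset$. Given $\cF_r$, each neighbor $u$ belongs to $C_r$ independently with probability $\min\{1,z_u(r)\}$. This gives the lower bound and the last claim. For the upper bound, $\E[|C_i|\mid\cF_r]\le3^{r-i}\ell_v(i)$. Apply Markov's inequality and a union bound over $i$.
\end{proof}

\subsection{Analysis of the Approximation Guarantee}

\begin{theorem}\label{thm:approx}
The cover returned by Algorithm~\ref{alg:base} has expected size $O(\alpha)\cdot\OPT$.
\end{theorem}

Let $X(e)=\sum_{S\ni e}X_S$. The theorem rests on the following two lemmas.

\begin{lemma}\label{lem:cost}
$\E\sum_SX_S=O(\alpha)\cdot\OPT$.
\end{lemma}

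\begin{lemma}\label{lem:coverage}
Every element $e$ satisfies $\E\exp(-15X(e))=O(s^{-2})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
The expected number of selected sets is at most $15\,\E\sum_SX_S$. An element $e$ lies in no selected set with probability $\E\exp(-15X(e))$. So in expectation the last line adds $O(n/s^2)=O(\OPT)$ further sets.
\end{proof}

Both lemmas follow from a bound on the load of a single set, which we prove in Section~\ref{sec:load}.

\begin{lemma}\label{lem:load}
Every set $S$ satisfies $\sum_{r<T}\E\,\ell_S(r)=O(V\alpha)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Since $\sum_{k\ge1}2/k^2<4$, the update rule gives $X_S\le4\sum_{r<T}H_S(r)w_S(r)$. By Lemmas~\ref{lem:test} and~\ref{lem:growth},
\[
\E[H_S(r)w_S(r)]\le\sum_{i\le r}6^{-(r-i)}\E[w_S(r)\ell_S(i)]\le\sum_{i\le r}2^{-(r-i)}\E[w_S(i)\ell_S(i)].
\]
Counting incidences in two ways gives $\sum_Sw_S(r)\ell_S(r)=\sum_ey_e(r)\ell_e(r)$. Therefore
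\begin{equation}\label{eq:transfer}
\E\sum_SX_S\le8\sum_e\sum_{r<T}\E[y_e(r)\ell_e(r)].
\end{equation}

Fix $e$, and write $y_r,\ell_r,H_r,p_r$ for its variables in round $r$. By Lemma~\ref{lem:growth} and $\gamma\le2$, we have $y_{r+1}\ell_{r+1}\le6\cdot16^{-H_r}y_r\ell_r$. Lemma~\ref{lem:test} and the inequality $x\exp(-x)\le1-\exp(-x)$ give
\[
\E[y_{r+1}\ell_{r+1}\mid\cF_r]\le6y_r\ell_r\Big(\frac1{16}+\exp(-\ell_r)\Big)\le\frac12y_r\ell_r+6y_rp_r .
\]
We sum over $r$ and use $y_0\ell_0\le1/s$ to get
\[
\sum_{r<T}\E[y_r\ell_r]\le\frac2s+12\sum_{r<T}\E[y_rH_r].
\]
A hit removes more than half of the weight, so $y_rH_r\le2(\gamma y_r-y_{r+1})$. Telescoping gives $\sum_{r<T}y_rH_r\le\frac2s+\frac2V\sum_{r<T}y_r$. Hence
\[
\sum_{r<T}\E[y_r\ell_r]\le\frac{26}s+\frac{24}V\sum_{r<T}\E\,y_r .
\]
Finally, \eqref{eq:dual} and Lemma~\ref{lem:load} show that
\[
\sum_e\sum_{r<T}\E\,y_e(r)\le\sum_Sx^*_S\sum_{r<T}\E\,\ell_S(r)=O(V\alpha)\cdot\OPT .
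\]
So the right side of~\eqref{eq:transfer} is $O(n/s+\alpha\cdot\OPT)=O(\alpha)\cdot\OPT$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coverage}]
Let $Z=\sum_{r<T}H_e(r)$ be the number of hits of $e$. We show that $Z$ is unlikely to be small, and that it is unlikely to be much larger than $X(e)$.

Fix a set $S\ni e$. For $T-V\le r<T$ we have $y_e(T)\le\gamma^Vy_e(r)\le3\ell_S(r)$. Averaging over these $V$ rounds, Lemma~\ref{lem:load} gives $\E\,y_e(T)=O(\alpha)=O(s)$. Now $y_e(T)=\gamma^T16^{-Z}/s$ and $\gamma^V\ge2$, so
\begin{equation}\label{eq:manyhits}
\E\,16^{-Z}=O(s^2)\cdot2^{-T/V}.
\end{equation}

Next, $\E[16^{H_e(r)}\mid\cF_r]=1+15p_e(r)\le\exp(15p_e(r))$. Conditioning on one round after another gives $\E[16^Z\exp(-15\sum_{r<T}p_e(r))]\le1$. By Lemma~\ref{lem:test},
\[
\sum_{r<T}p_e(r)\le2\sum_{r<T}\ell_e(r)\le2X(e)+2Tt\omega=2X(e)+\frac{T}{50V}.
\]
Hence $\E[16^Z\exp(-30X(e))]\le\exp(0.3\,T/V)\le2^{T/(2V)}$. By the Cauchy--Schwarz inequality and~\eqref{eq:manyhits},
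\[
\big(\E\exp(-15X(e))\big)^2\le\E[16^Z\exp(-30X(e))]\cdot\E\,16^{-Z}=O(s^2)\cdot2^{-T/(2V)}=O(s^{-4}).\qedhere
\]
\end{proof}

\subsection{Bounding the Load of a Set}\label{sec:load}

The load of a set rises slowly, so a very high load is preceded by a long stretch of high load. During such a stretch the set is hit in almost every round, and its weight keeps doubling. Between two stretches the weight falls only polynomially in the length of the gap. As the weight stays in $[\omega,1]$, there cannot be many long stretches.

\begin{proof}[Proof of Lemma~\ref{lem:load}]
Write $\ell_r,w_r,H_r$ for the variables of $S$, and let $\Lambda=\log(1/\omega)$. The update rules and Lemma~\ref{lem:test} give the following facts.
\begin{enumerate}[(a)]
\item $\ell_0\le1$ and $\ell_{r+1}\le\gamma\ell_r$. If $w_r=1$, then all elements of $S$ are hit, so $\ell_{r+1}=\gamma\ell_r/16$.
\item If $i<r$ and $H_i=1$, then $w_r\ge\min\{1,\,2w_i/(r-i)^2\}$.
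\end{enumerate}
Fix an integer $j\ge1$. A \emph{run} is a maximal interval of rounds in $\{0,\dots,T-1\}$ on which $\ell_r>2^j$, provided that $\ell_r>4^j$ in at least one of its rounds. Let $J$ be the number of runs and $M_j$ their total length. Let $F_j$ count the rounds $r<T$ with $\ell_r>2^j$ and $H_r=0$. By Lemma~\ref{lem:test},
\begin{equation}\label{eq:miss}
\E F_j\le T\exp(-2^j).
\end{equation}
We claim that, for every outcome of the randomness,
\begin{equation}\label{eq:runs}
M_j\le2\Lambda\cdot\one[j<8\Lambda/V]+28jF_j+8T\cdot8^{-j}.
\end{equation}
We may assume $M_j>F_j$, and in particular $J\ge1$.

\emph{Runs are long.} Consider a run $[a,b]$ of length $k$. By (a) and maximality, $a\ge1$ and $\ell_{a-1}\le2^j$. Thus $\gamma^k2^j>4^j$. As $\log\gamma\le2/V$, we get $k\ge jV/2$. Consequently
\begin{equation}\label{eq:long}
M_j\ge jV/2\qquad\text{and}\qquad J\le\frac{2M_j}{jV}\le\frac{M_j}{32j}.
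\end{equation}

\emph{The weight is usually below $1$.} Suppose that $c$ rounds of $[a,b-1]$ have $w_r=1$. Then (a) gives $2^j<\ell_b\le2^j\gamma^k16^{-c}$, so $c\le k/4$. In total, at most $M_j/4+J$ rounds of the runs have $w_r=1$.

\emph{The weight must grow.} List the rounds of the runs in which $S$ is hit as $r_1<\dots<r_p$, so that $p\ge M_j-F_j\ge1$. Put $g_i=r_{i+1}-r_i$. By (b),
\[
\log w_{r_{i+1}}-\log w_{r_i}\ge\one[w_{r_{i+1}}<1]-2\log g_i .
\]
(If $w_{r_{i+1}}=1$, the left side is nonnegative.) Summing over $i<p$ gives
\[
\Lambda\ge(p-1)-(M_j/4+J)-2\sum_{i<p}\log g_i .
\]
If $g_i>1$, then either $r_i$ ends a run or round $r_i+1$ is counted by $F_j$. So at most $J+F_j$ gaps exceed $1$. For these we use $\log g\le3j+g\cdot8^{-j}$, which follows from $\log x\le x$. As $\sum_ig_i\le T$, we obtain $\sum_i\log g_i\le3j(J+F_j)+T\cdot8^{-j}$. Together with $J\ge1$ and~\eqref{eq:long}, this yields
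\[
\Lambda\ge\frac34M_j-8jJ-7jF_j-2T\cdot8^{-j}\ge\frac12M_j-7jF_j-2T\cdot8^{-j}.
\]
If $j<8\Lambda/V$, this implies~\eqref{eq:runs}. Otherwise $\Lambda\le jV/8\le M_j/4$ by~\eqref{eq:long}, and~\eqref{eq:runs} follows again.

\emph{Summing over $j$.} A round with $4^j<\ell_r\le4^{j+1}$ is counted by $M_j$. Let $\beta=\Lambda/V$. By~\eqref{eq:miss} and~\eqref{eq:runs},
\[
\sum_{r<T}\E\,\ell_r\le4T+\sum_{j\ge1}4^{j+1}\E M_j=O(T)+O(\Lambda\cdot2^{16\beta})=O(T+V\cdot2^{17\beta}).
\]
Here $\beta=(\log t+\log(100V))/V\le\frac1{17}\log\alpha+1$, so $2^{17\beta}=O(\alpha)$. Also $T=O(V\log s)=O(V\alpha)$.
\end{proof}

\section{LCA Simulation of the Base Algorithm}\label{sec:sim}

The \emph{$r$-history} of a vertex $v$ consists of $z_v(0),\dots,z_v(r)$ and $H_v(0),\dots,H_v(r-1)$.

\begin{lemma}\label{lem:sim}
For every vertex and every random tape, the $r$-history can be computed with at most $72^r$ queries.
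\end{lemma}
\begin{proof}
Let $Q(r)$ be the worst-case number of queries of the following recursion. The $0$-history is known in advance, so $Q(0)=0$. The $(r+1)$-history of $v$ is determined by its $r$-history and by $\textsc{Test}(v,r)$.

To run the test, query $v$ and compute $C_0$ from the tape. Lemma~\ref{lem:growth} implies $C_{i+1}\subseteq C_i$. So if the test does not stop at $i<r$, we can find $C_{i+1}$ from the $(i+1)$-histories of the members of $C_i$, and there are fewer than $18^{r-i}$ of them. Therefore
\[
Q(r+1)\le Q(r)+1+\sum_{i=0}^{r-1}18^{r-i}Q(i+1).
\]
By induction, the right side is at most $2\cdot72^r+72^{r+1}\sum_{k\ge1}4^{-k}\le72^{r+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
To decide whether Algorithm~\ref{alg:base} returns $S$, it suffices to know the lists of the elements of $S$, and the values $X_{S'}$ for the at most $st+1$ sets $S'$ within distance two of $S$. By Lemma~\ref{lem:sim} this takes $O(st\cdot72^T)$ queries. Since $T=O(\log s+\log s\log t/\log\alpha)$ and $\alpha\le s$, this is $s^{O(1)}t^{O(\log s/\log\alpha)}$. Theorem~\ref{thm:approx} bounds the size of the cover.

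For the fractional cover take $\alpha=\log s$. Set $x_S=1$ if $S$ is the first set of an element $e$ with $15X(e)<\ln s$. Otherwise set $x_S=\min\{1,15X_S/\ln s\}$. This is a fractional cover, and it can be computed from the same information. By Lemma~\ref{lem:coverage} and Markov's inequality, $\Pr[15X(e)<\ln s]=O(1/s)$. With Lemma~\ref{lem:cost}, the expected value is $O(\OPT+n/s)=O(\OPT)$.
\end{proof}

Algorithm~\ref{alg:base} is also a distributed algorithm on the incidence graph. For $\alpha=\log s$ it takes $O(\log s+\log s\log t/\log\log s)$ rounds.

\section{A Matching Lower Bound}\label{sec:lower}

\subsection*{Overview of Our Approach}

Elements have hidden types $1,\dots,L$, and each type is about $K$ times rarer than the one before. Sets have colors $1,\dots,L$, and each color is $K$ times smaller than the one before. Type $c$ can be covered cheaply by \emph{good} sets of color $c$, which contain only elements of that type. These are hidden among decoys of the same color, which consist mostly of elements of type $c-1$. Only type $1$ is directly visible. Covering type $L$ with decoys is too expensive, so an LCA has to prefer the good sets of color $L$ to their decoys. We show that it cannot tell them apart.

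\subsection{The Hard Instances}

Let $s,t,\alpha$ be as in Theorem~\ref{thm:lower}, and put
\[
\lambda=\lceil\log s\rceil,\quad K=\lceil13\alpha\lambda^2\rceil,\quad L=\Big\lfloor\frac{\log s}{\log K}\Big\rfloor-3,\quad d=\Big\lfloor\frac tL\Big\rfloor,\quad\eps=\frac\lambda d,\quad\mu=2(K^2-K+1).
\]
Since $\alpha\ge2$ and $\lambda\le2\alpha$, we have $K\le\alpha^9$. Hence $t\ge K^2$ and $11\le L\le\lambda$. It follows that
\begin{equation}\label{eq:params}
L-3\ge\frac{\log s}{18\log\alpha},\qquad8\eps\le\frac{16\lambda^2}t\le\frac Kt\le t^{-1/2},\qquad\mu K^L\le K^{L+3}\le s .
\end{equation}

\paragraph{Elements.}
A fraction $\pi_k$ of the $n$ elements has \emph{type} $k$, where $\pi_k=(K-1)K^{-k}$ for $1\le k<L$ and $\pi_L=K^{-(L-1)}$. Thus $\sum_{k\ge j}\pi_k=K^{-(j-1)}$. Write $\pi(B)=\sum_{k\in B}\pi_k$, and let $n_L=n\pi_L$.

Every element has $d$ \emph{ports} of each color $c\in\{2,\dots,L\}$. Elements of type $1$ also have one port of color $1$. Each port of color at least $2$ is marked \emph{special} or \emph{ordinary}. Within each type, every pattern of marks occurs with exactly the frequency it would have if the ports were special independently with probability $\eps$.

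\paragraph{Sets.}
A set of color $c$ has $s_c=\mu K^{L-c+1}$ \emph{slots}. There are $n\pi_1/s_1$ sets of color $1$, and all their slots have type $1$. For $c\ge2$ consider two partitions of the types into \emph{blocks}:
\begin{align*}
\text{ordinary:}&\quad\{1\},\dots,\{c-2\},\ \{c-1,\dots,L\};\\
\text{special:}&\quad\{1\},\dots,\{c-2\},\ \{c\},\ \{c-1,\dots,L\}\setminus\{c\}.
\end{align*}
For each ordinary block $B$ there are $n\pi(B)(d-\lambda)/s_c$ ordinary sets of color $c$ with block $B$. For each special block $B$ there are $n\pi(B)\lambda/s_c$ special ones. A set of color $c$ with block $B$ has $s_c\pi_k/\pi(B)$ slots of type $k$, for each $k\in B$.

These numbers of slots are integers, and each is at least $2$. Indeed, $K^{L-1}\pi_k$ is a positive integer, and the number of slots of type $k$ equals
\begin{equation}\label{eq:slots}
\begin{cases}
s_c&\text{if $B$ is a singleton},\\
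\mu\cdot K^{L-1}\pi_k&\text{if $B=\{c-1,\dots,L\}$},\\
2K^2\cdot K^{L-1}\pi_k&\text{if $B=\{c-1,\dots,L\}\setminus\{c\}$ and $c<L$}.
\end{cases}
\end{equation}
The sets of color $1$, and the special sets of color $c$ with block $\{c\}$, are called \emph{good}.

\paragraph{Incidences.}
The \emph{class} of a port or slot consists of its color, its mark and its type, which it inherits from its vertex where applicable. Each class has equally many ports and slots, namely $n\pi_k\lambda$ if special, $n\pi_k(d-\lambda)$ if ordinary, and $n\pi_1$ for color $1$. All these numbers are at least $n_L$. We match the ports and slots of each class uniformly at random.

An element lists its ports by color and then by index. A set lists its slots in uniformly random order. Elements and sets receive their names through uniformly random permutations. A repeated incidence is kept only once. Sets have size at most $s_1\le s$, and elements have frequency at most $(L-1)d+1\le t$.

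\paragraph{The size of the instance.}
Let $q=t^{(L-3)/2}$ and $U=2q(s+t)$. We take $n$ to be the least multiple of $s_1K^{L-1}d^{(L-1)d}$ for which $n_L\ge16\lambda U^2(s+t)$. Then all the counts above are integers, and $\log n=O((t+\log s)\log t)$.

\begin{lemma}\label{lem:opt}
Every instance so constructed has $\OPTI\le\lambda^2n_L/(\mu K)$.
\end{lemma}
\begin{proof}
Let $R=n/s_1=n_L/(\mu K)$. There are at most $R$ good sets of color $1$. There are $n\pi_c\lambda/s_c\le\lambda R$ good sets of each color $c\ge2$. An element of type $c$ lies in a good set unless $c\ge2$ and it has no special port of color $c$. So at most $n(1-\eps)^d\le n\exp(-\lambda)\le n/s\le R$ elements remain, and we cover them one by one. The total is at most $((L-1)\lambda+2)R\le\lambda^2R$.
\end{proof}

Consider an LCA with answers in $[0,1]$. Let $x_G$ be its expected answer on a uniformly random good set of color $L$. Let $x_O$ be its expected answer on a uniformly random ordinary set of color $L$ with block $\{L-1,L\}$. Both expectations are also over the instance and the tape. The rest of the section establishes the following lemma.

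\begin{lemma}\label{lem:same}
If the query complexity is at most $q$, then $|x_G-x_O|\le1/(4\lambda)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By~\eqref{eq:params}, $q\ge t^{\log s/(36\log\alpha)}$. Suppose that the query complexity is at most $q$, and let $W=\E\sum_Sx_S$ on the random instance. Let $\tau_S$ be the number of slots of type $L$ in $S$. Whenever the answers form a fractional cover, $\sum_S\tau_Sx_S\ge n_L$. Hence $\E\sum_S\tau_Sx_S\ge n_L/2$.

By~\eqref{eq:slots}, every set other than the good sets of color $L$ has $\tau_S\le2K^2\le2\mu$. Such sets contribute at most $2\mu W$ to this expectation. The good sets of color $L$ have $\lambda n_L$ slots in total, and they contribute $x_G\lambda n_L$.

The sets defining $x_O$ have $\mu$ slots of type $L$ each, and $(d-\lambda)n_L\ge\lambda n_L$ such slots in total. So $x_O\lambda n_L\le\mu W$. By Lemma~\ref{lem:same},
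\[
n_L/2\le2\mu W+x_G\lambda n_L\le3\mu W+n_L/4 .
\]
Thus $W\ge n_L/(12\mu)$. On the other hand, the approximation guarantee and Lemma~\ref{lem:opt} give $W\le\alpha\lambda^2n_L/(\mu K)\le n_L/(13\mu)$, a contradiction.
\end{proof}

\subsection{Exploring Random Trees}

Near a given vertex, the instance looks like a random rooted tree with ordered children. We define the laws of its subtrees recursively.
\begin{itemize}
\item $\El_c(k)$ is the law below an element of type $k$ entered through a port of color $c$. The root has one child for each of its other ports. The subtrees are independent, and a child of color $c'$ has law $\St_{c'}(k)$.
\item $\St_c(B,k)$ is the law below a set of color $c$ with block $B$ entered through a slot of type $k$. The root has one child for each of its other slots, in uniformly random order. Given the order, the subtrees are independent, and a child of type $k'$ has law $\El_c(k')$.
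\item For $c\ge2$, $\St_c(k)$ is the mixture $(1-\eps)\St_c(B,k)+\eps\,\St_c(B',k)$, where $B$ and $B'$ are the ordinary and special blocks of color $c$ that contain $k$. For color $1$, $\St_1(1)=\St_1(\{1\},1)$.
\end{itemize}
An \emph{explorer} adaptively probes distinct vertices, each being the root or a child of a vertex already probed. A probe reveals the number of children and the colors of the edges leading to them. It does not reveal types, marks or blocks. The \emph{cost} is the number of probes. For a fixed explorer, $\TV(P,P')$ denotes the total variation distance between its transcripts on trees drawn from $P$ and from $P'$.

\begin{definition}
Let $\dist_h(P\mid P')$ be the least $\delta\ge0$ such that $\TV(P,P')\le\delta\cdot\E_{P'}[\cost]$ for every deterministic explorer that probes only vertices of depth less than $h$.
\end{definition}

This quantity is nondecreasing in $h$, and $\dist_0=0$. It is at most $1$, because a deterministic explorer either never probes or always probes the root. By convexity of total variation distance, two mixtures with the same coefficients satisfy
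\begin{equation}\label{eq:mix}
\dist_h\Big(\sum_i\theta_iP_i\ \Big|\ \sum_i\theta_iP'_i\Big)\le\max_i\dist_h(P_i\mid P'_i).
\end{equation}
The next lemma handles adaptivity.

\begin{lemma}\label{lem:product}
Suppose that the root gives the same fixed answer under $P$ and $P'$. Suppose that the subtrees of its children are independent, with laws $P_i$ under $P$ and $P'_i$ under $P'$. Then every deterministic explorer that probes only at depths less than $h+1$ satisfies
\[
\TV(P,P')\le\sum_i\dist_h(P_i\mid P'_i)\cdot\E_{P'}[\cost_i],
\]
where $\cost_i$ counts the probes in subtree $i$. In particular, $\dist_{h+1}(P\mid P')\le\max_i\dist_h(P_i\mid P'_i)$.
\end{lemma}
\begin{proof}
Let $\sigma_i$ be the part of a transcript that concerns subtree $i$. Let $P_i(\sigma_i)$ be the probability that a tree drawn from $P_i$ gives the recorded answers to the recorded probes. The transcript has probability $\prod_iP_i(\sigma_i)$ under $P$, and likewise for $P'$. With $R_i=P_i(\sigma_i)/P'_i(\sigma_i)$ we get
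\[
\TV(P,P')=\E_{P'}\Big(1-\prod_iR_i\Big)^+\le\sum_i\E_{P'}(1-R_i)^+ .
\]
Condition on all subtrees except the $i$-th. The explorer then acts on subtree $i$ as a deterministic explorer with transcript $\sigma_i$. The conditional expectation of $(1-R_i)^+$ is exactly $\TV(P_i,P'_i)$ for that explorer. It is therefore at most $\dist_h(P_i\mid P'_i)$ times the conditional expectation of $\cost_i$. Now average over the other subtrees.
\end{proof}

\begin{lemma}\label{lem:types}
Let $\delta_j=(8\eps)^{j-1}$. For all $h$, all colors $c\ge2$ and all types $a,b\ge j$,
\[
\dist_h(\El_c(a)\mid\El_c(b))\le\delta_j .
\]
\end{lemma}
\begin{proof}
We use induction on $h$, the case $h=0$ being trivial. Assume the statement for $h$. We first derive two bounds for trees rooted at sets of a color $c\ge2$.
\begin{enumerate}[(i)]
\item Suppose that $P$ and $P'$ are mixtures of laws $\St_c(B,k)$, and that under both of them all children of the root have types at least $j$. Then $\dist_h(P\mid P')\le\delta_j$.
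\item If $a\ne b$ lie in a block $B$, then $\dist_h(\St_c(B,a)\mid\St_c(B,b))\le\delta_{\min\{a,b\}}/2$.
\end{enumerate}
It suffices to prove these for $\dist_{h+1}$. For (i), couple the two sequences of child types independently. Then apply~\eqref{eq:mix}, Lemma~\ref{lem:product} and the induction hypothesis.

For (ii), draw the sequence of child types from $\St_c(B,b)$. It has at least two entries equal to $a$. Changing a uniformly random one of them to $b$ produces the sequence of child types of $\St_c(B,a)$. Fix the first sequence. If position $i$ is changed, Lemma~\ref{lem:product} bounds the total variation distance by $\delta_{\min\{a,b\}}\E[\cost_i]$. This expectation is taken under the first sequence, whichever $i$ is chosen. Its average over the two or more choices of $i$ is thus at most $\E[\cost]/2$. Averaging over the first sequence proves (ii).

Now we prove the statement for $h+1$. As $\delta_1=1$ and $\delta_j$ decreases with $j$, we may assume $a\ne b$ and $j=\min\{a,b\}\ge2$. Neither root has a port of color $1$, so both give the same answer. By Lemma~\ref{lem:product} it suffices to show that $\dist_h(\St_c(a)\mid\St_c(b))\le\delta_j$ for every color $c\ge2$. There are three cases.

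\emph{Case $c>j$.} A block of color $c$ that contains $a$ or $b$ is either a singleton or a subset of $\{c-1,\dots,L\}$. So all child types are at least $j$, and (i) applies.

\emph{Case $c<j$.} Here $a,b\ge c+1$, so they lie in the same ordinary block and in the same special block. Apply (ii) and~\eqref{eq:mix}.

\emph{Case $c=j$.} Write $\St_j(a)=(1-\eps)P_0+\eps P_1$ and $\St_j(b)=(1-\eps)P'_0+\eps P'_1$, separating the ordinary and special parts. Both types lie in the ordinary block $\{j-1,\dots,L\}$, so (ii) applies to $P_0$ and $P'_0$. Under all four laws the child types are at least $j-1$. Hence, by (i) and the triangle inequality, every deterministic explorer that probes at depths less than $h$ satisfies
\begin{align*}
\TV(\St_j(a),\St_j(b))&\le(1-\eps)\TV(P_0,P'_0)+\eps\big(\TV(P_1,P'_0)+\TV(P'_1,P'_0)\big)\\
&\le\big((1-\eps)\delta_j/2+2\eps\delta_{j-1}\big)\,\E_{P'_0}[\cost]\\
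&\le\big(\delta_j/2+4\eps\delta_{j-1}\big)\,\E_{\St_j(b)}[\cost]=\delta_j\,\E_{\St_j(b)}[\cost].
\end{align*}
The last inequality uses $(1-\eps)\E_{P'_0}[\cost]\le\E_{\St_j(b)}[\cost]$ and $\eps\le1/2$.
\end{proof}

\subsection{From Trees to Instances}

\begin{proof}[Proof of Lemma~\ref{lem:same}]
Run the LCA on a uniformly random set from one of the two families, and expose the instance as the run proceeds. Call a vertex \emph{seen} once its name has been the input, a query, or part of an answer. At most $U$ vertices are seen.

When a vertex is first queried, we expose the partners of its unmatched ports or slots one at a time. Each partner is uniform among the unmatched slots or ports of the same class. Each new vertex receives a uniformly random unused name. If the LCA queries a name not yet seen, its owner is uniform among the unseen elements or sets.

Define an \emph{ideal} process in the same way, with one change. Each partner is drawn uniformly from \emph{all} slots or ports of its class, each owner is drawn from all elements or sets, and a fresh copy of the drawn vertex is used. The two processes can be coupled to agree until the ideal one draws a vertex that has already been seen. Until then, no queried vertex has a repeated incidence.

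There are at most $U$ draws, and the seen vertices have at most $U(s+t)$ ports and slots. Every class has at least $n_L$ ports. There are also at least $n_L$ elements and $n_L/s$ sets. So the coupling fails with probability at most $U^2(s+t)/n_L\le1/(16\lambda)$.

In the ideal process the LCA explores a forest. The marks of the other ports of a newly reached element are independent, and each is special with probability $\eps$. The other slots of a newly reached set appear in uniformly random order. Hence the input set is the root of a tree with $s_L$ children. Given their types $k$, their subtrees are independent with laws $\El_L(k)$. In both families all these types lie in $\{L-1,L\}$.

The remaining data are the tape, the names, the other trees of the forest, and the position of the parent in each list. That position is uniform among the entries of the relevant color. These data are independent of the input tree and have the same law for both families, so an explorer can generate them by itself. The LCA thus becomes a mixture of deterministic explorers of cost at most $q$.

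Couple the two sequences of child types independently, and apply~\eqref{eq:mix} and Lemmas~\ref{lem:product} and~\ref{lem:types}. The expected answers in the two ideal processes then differ by at most
\[
q\,\delta_{L-1}\le t^{(L-3)/2}\,t^{-(L-2)/2}=t^{-1/2}\le\frac1K\le\frac1{8\lambda}.
\]
Adding the failure probabilities of the two couplings gives $|x_G-x_O|\le1/(4\lambda)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARVX} N.~Alon, R.~Rubinfeld, S.~Vardi, and N.~Xie. Space-efficient local computation algorithms. In \emph{SODA}, pages 1132--1139, 2012.

\bibitem{BRR} S.~Behnezhad, M.~Roghani, and A.~Rubinstein. Local computation algorithms for maximum matching: New lower bounds. In \emph{FOCS}, 2023. arXiv:2311.09359.

\bibitem{BW} O.~Bousquet and M.~K. Warmuth. Tracking a small set of experts by mixing past posteriors. \emph{Journal of Machine Learning Research}, 3:363--396, 2002.

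\bibitem{Gha} M.~Ghaffari. Local computation of maximal independent set. In \emph{FOCS}, 2022. arXiv:2210.01104.

\bibitem{GK} M.~D. Grigoriadis and L.~G. Khachiyan. A sublinear-time randomized approximation algorithm for matrix games. \emph{Operations Research Letters}, 18(2):53--58, 1995.

\bibitem{GMRV} C.~Grunau, S.~Mitrovi\'c, R.~Rubinfeld, and A.~Vakilian. Improved local computation algorithm for set cover via sparsification. In \emph{SODA}, 2020. arXiv:1910.14154.

\bibitem{GKL} A.~Gupta, G.~Kehne, and R.~Levin. Random order online set cover is as easy as offline. In \emph{FOCS}, 2021.

\bibitem{Joh} D.~S. Johnson. Approximation algorithms for combinatorial problems. \emph{Journal of Computer and System Sciences}, 9(3):256--278, 1974.

\bibitem{KMNT} M.~Kapralov, S.~Mitrovi\'c, A.~Norouzi-Fard, and J.~Tardos. Space efficient approximation to maximum matching size from uniform edge samples. In \emph{SODA}, 2020. arXiv:1907.05725.

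\bibitem{KY} C.~Koufogiannakis and N.~E. Young. A nearly linear-time PTAS for explicit fractional packing and covering linear programs. \emph{Algorithmica}, 70(4):648--674, 2014.

\bibitem{KMW} F.~Kuhn, T.~Moscibroda, and R.~Wattenhofer. The price of being near-sighted. In \emph{SODA}, pages 980--989, 2006.

\bibitem{Lov} L.~Lov\'asz. On the ratio of optimal integral and fractional covers. \emph{Discrete Mathematics}, 13(4):383--390, 1975.

\bibitem{MRRS} S.~Mitrovi\'c, S.~Ramachandran, R.~Rubinfeld, and M.~Singhal. Improved local computation algorithms for greedy set cover via retroactive updates. arXiv:2603.23715, 2026.

\bibitem{NO} H.~N. Nguyen and K.~Onak. Constant-time approximation algorithms via local improvements. In \emph{FOCS}, pages 327--336, 2008.

\bibitem{PR} M.~Parnas and D.~Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theoretical Computer Science}, 381(1--3):183--196, 2007.

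\bibitem{RTVX} R.~Rubinfeld, G.~Tamir, S.~Vardi, and N.~Xie. Fast local computation algorithms. arXiv:1104.1377, 2011.

\bibitem{YYI} Y.~Yoshida, M.~Yamamoto, and H.~Ito. Improved constant-time approximation algorithms for maximum matchings and other optimization problems. \emph{SIAM Journal on Computing}, 41(4):1074--1093, 2012.

\end{thebibliography}

\end{document}
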